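\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\tE{{\widetilde E}}
\def\11{{\mathbf 1}}
\def\dbar{\bar\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Degree Bounds for Holonomic Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the degree of the characteristic cycle of a holonomic system bounds the degrees of its equations. A holonomic module of multiplicity $e$ over the Weyl algebra $A_n$ is isomorphic to $A_n/I$ for a left ideal $I$ generated by operators of degree at most $9e^2$. The bound does not depend on $n$, and no regularity or semisimplicity is assumed.

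The proof rests on a global generation theorem. A flat connection of rank $e$ and slope at most $m$ on affine space is generated by sections whose order at infinity is $O(me)$, and this rate of growth is optimal. We obtain the sections from the harmonic metrics of the $\lambda$-connections $\lambda\nabla$ as $\lambda$ tends to zero.
\end{abstract}

\maketitle

\section{Introduction}

A system of linear partial differential equations with polynomial coefficients determines a module over the Weyl algebra, and the module determines a characteristic cycle. Much is known about the passage from the equations to the cycle. Smith \cite{Sm} proves that, for every weight filtration whose associated graded ring is the polynomial ring, the components of the characteristic variety of a holonomic module all have dimension $n$. Aschenbrenner and Leykin \cite{AL} bound the degrees of the Gr\"obner bases from which these varieties are computed. This paper goes in the other direction and asks how complicated a system with a small characteristic cycle can be.

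The question lies behind the moduli theory of holonomic modules. Kontsevich \cite{Ko} proposes a correspondence between families of holonomic modules and families of Lagrangian cycles. Esnault and Langer asked whether connections of bounded rank and irregularity form a bounded family, and Hu and Teyssier \cite{HT} bounded the cohomology of such connections on surfaces. The closest earlier work is that of Mochizuki \cite{M4}. He answers the question of Esnault and Langer, and he proves that the holonomic modules on a smooth projective variety whose characteristic cycles are dominated by a given cycle form a bounded family. These theorems assert that a parameter space exists and state no estimate for the equations. Our aim is an explicit estimate which is polynomial in the degree of the cycle and uniform in the number of variables.

Write $A=A_n(k)$ for the Weyl algebra in $x_1,\dots,x_n,\partial_1,\dots,\partial_n$, and $A_{\le d}$ for the space of operators of total degree at most $d$. This is the filtration with weight vector $(\11,\11)$. A nonzero holonomic module $M$ has a good filtration $\Gamma$ with $\dim\Gamma_j=e\,j^n/n!+O(j^{n-1})$. The integer $e$ is the {\sf multiplicity} of $M$. It is the degree of the characteristic cycle supported on $\Ch_{(\11,\11)}(M)$.

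\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic zero, and let $M$ be a nonzero holonomic $A_n(k)$-module of multiplicity $e$.
\begin{enumerate}
\item There is an isomorphism $M\cong A/I$, where $I$ is a left ideal generated by operators of degree at most $9e^2$.
\item The module $M$ has a presentation with at most $e\binom{n+4e}{n}$ generators and with relations of degree at most $5e$.
\end{enumerate}
\end{theorem}

For $n=1$, an ideal $I$ as in (1) contains no nonzero operator of degree less than $e$. The best bound therefore lies between $e$ and $9e^2$; we do not determine it. Holonomicity is essential, because the nonzero left ideals of $A_1(\CC)$ all have multiplicity one but form an unbounded family \cite{BW}. It is also worth comparing the commutative situation, where the regularity of a homogeneous prime ideal is not bounded by any polynomial in its degree \cite{MP}.

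Two consequences are proved in Section~6. For fixed $n$, the ideal $I$ has Gr\"obner bases of degree polynomial in $e$ for all term orders. Furthermore, a holonomic module on a projective variety, with characteristic cycle of degree $d$, is the minimal extension of a system of equations of degree at most $9d^2$. The latter is a quantitative form of Mochizuki's boundedness theorem for holonomic modules.

We deduce Theorem~\ref{main} from a statement about connections. A section $u$ of an algebraic flat connection on $\CC^n$ has an order $\ord u$ at infinity, defined by the Deligne--Malgrange filtration. Roughly, it is the degree of $u$ once the exponential factors are removed; see Section~2.

\begin{theorem}\label{identity}
Let $E$ be an algebraic flat connection on $\CC^n$ of rank $e$ and of slope at most $m$ at infinity, where $m\ge1$ is an integer. There are finitely many $u_i\in E$ and $v_i\in E^\vee$ such that
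\[
\id_E=\sum_i u_i\otimes v_i\qquad\text{and}\qquad \ord u_i+\ord v_i\le m(e-1)+2 .
\]
In particular, $E$ is generated over $\CC[x]$ by sections of order at most $\frac32m(e-1)+2$.
\end{theorem}

Example~\ref{airy} shows that sections of order $\frac12(m-1)(e-1)$ may be needed. Thus the growth in $m$ and $e$ is the correct one.

The proof uses the harmonic metrics $h_\lambda$ of the $\lambda$-connections $\lambda\nabla$, whose existence is due to Mochizuki \cite{M1,M3}. On the ball of radius $R$, the metric with $\lambda=R^{-m}$ is almost flat. It differs from $h_1$ by a factor of about $\lambda^{-2(e-1)}$ at worst. So $L^2$ methods give frames of controlled size on large balls, and a flatness argument converts these into polynomial sections. The limit $\lambda\to0$ is suggested by work of Simpson \cite{S3} and of Collier and Wentworth \cite{CW} on compact curves. Our comparison of metrics adapts arguments of Uhlenbeck and Yau \cite{UY} and of Simpson \cite{S1}. We do not use the results of \cite{M4}.

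Section~2 turns a holonomic module into a connection and introduces orders and Rees modules. Section~3 collects the facts that we need about harmonic metrics. Section~4 contains the two estimates which are uniform in $\lambda$, and Section~5 applies them to construct sections on balls. The theorems above are proved in Section~6.

\section{Connections, Orders and Rees Modules}

Until Section~6, the ground field is $\CC$. A {\sf connection} is an $A$-module $E$ which is finitely generated over $\CC[x]$. It is then a free $\CC[x]$-module, and its submodules and quotients are again connections. We write $E^\vee$ for the dual connection and $H\subset\PP^n$ for the hyperplane at infinity.

\subsection*{The order of a section}
Put $z=x_1$. Near a general point of $H$, complete along $H$ and adjoin a root of $1/z$. By the Levelt--Turrittin decomposition, $E$ acquires a basis $\eta_1,\dots,\eta_e$ with
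\[
\nabla\eta_j=d\varphi_j\,\eta_j+\sum_i a_{ij}\,\eta_i\,\frac{dz}{z}.
\]
Here $(a_{ij})$ is a constant matrix in Jordan form, and $a_{ij}=0$ unless $\varphi_i=\varphi_j$. The connection has {\sf slope at most $m$} if $\deg_z\varphi_j\le m$ for all $j$. This property passes to duals and subquotients. The {\sf order} of a section is
\[
\ord\Big(\sum f_i\eta_i\Big)=\max_i\big(\deg_z f_i+\operatorname{Re}a_{ii}\big).
\]
It does not depend on the choices, and it defines the Deligne--Malgrange filtration along $H$; see \cite{Ma} and \cite[Chapter~2]{M1}. The following properties are read off from the definition.
\begin{itemize}
\item For $f\in\CC[x]$, we have $\ord(fu)=\deg f+\ord u$. The order on a submodule is the restriction of the order on $E$.
\item We have $\deg\langle v,u\rangle\le\ord v+\ord u$ and $\ord(u_1\wedge\dots\wedge u_r)\le\sum\ord u_i$.
\item A connection of rank one has the form $\CC[x]\exp(p)$ with $p$ a polynomial, and $\ord(f\exp(p))=\deg f$.
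\item If the slope is at most $m$, with $m\ge1$, then $\ord(\partial_iu)\le\ord u+m-1$.
\end{itemize}

\begin{lemma}\label{wronskian}
Let $E$ have rank $e$ and slope at most $m$, with $m\ge 1$, and let $u\in E$ be nonzero. Then $\ord u\ge-\frac12(m-1)(e-1)$, and $u$ vanishes at the origin to order at most $\ord u+\frac12m(e-1)$.
\end{lemma}

\begin{proof}
We may replace $E$ by $Au$. The spans over $\CC(x)$ of the derivatives of $u$ of order at most $j$ increase strictly until they stabilize. So there are independent derivatives $\partial^{\alpha_1}u,\dots,\partial^{\alpha_e}u$ with $|\alpha_i|\le i-1$. Their exterior product is $f\exp(p)$, where $0\le\deg f\le e\ord u+(m-1)\binom e2$. If $u$ vanishes to order $\nu$, then $f$ vanishes to order at least $e\nu-\binom e2$. Both claims follow.
\end{proof}

\begin{example}\label{airy}
Let $n=1$, and let $E$ be generated by $u$ with $\partial^eu=x^{e(m-1)}u$. In the basis $x^{-(m-1)i}\partial^iu$, for $0\le i<e$, the connection matrix is $x^{m-1}$ times a cyclic permutation, plus $x^{-1}$ times the diagonal matrix with entries $-(m-1)i$. Diagonalizing the first term shows that the slope is $m$ and that every $a_{ii}$ equals $-\frac12(m-1)(e-1)$. Hence
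\[
\ord\Big(\sum f_i\,\partial^iu\Big)=\max_i\big(\deg f_i+(m-1)i\big)-\tfrac12(m-1)(e-1).
\]
Every generating set of $E$ over $\CC[x]$ contains a section with $f_{e-1}\ne0$. Such a section has order at least $\frac12(m-1)(e-1)$.
\end{example}

\subsection*{Rees modules}
Let $S=\CC[t,y_1,\dots,y_n]$ be the Rees ring of $\CC[x]$, where $y_i=tx_i$. Put
\[
E_{\le j}=\{u\in E:\ord u\le j\},\qquad \tE=\bigoplus_{j\in{\mathbb Z}}E_{\le j}\,t^j\subset E[t,t^{-1}].
\]
The rational sections of order at most zero form a lattice over the local ring of $H$. This lattice and $E$ define a reflexive sheaf on $\PP^n$, whose module of twisted sections is $\tE$. Thus $\tE$ is a finitely generated reflexive graded $S$-module.

The lattice has a basis with orders in $(-1,0]$ whose dual basis has orders in $[0,1)$. Therefore every homogeneous element $wt^d$ of $\Hom_S(\tE,S)\subset E^\vee[t,t^{-1}]$ satisfies
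\begin{equation}\label{dualorder}
\ord w<d+1 .
\end{equation}

\subsection*{Generic position}
The next proposition is a global version of the generic position used by Kashiwara and Kawai \cite{KK} for microdifferential systems. The group $\mathrm{Sp}_{2n}(\CC)$ acts on $A$ and preserves each $A_{\le d}$.

\begin{proposition}\label{position}
Let $M$ be holonomic of multiplicity $e$. After twisting by a general element of $\mathrm{Sp}_{2n}(\CC)$, the module $M$ is a connection of rank $e$ and slope at most $2$.
\end{proposition}

\begin{proof}
The group acts transitively on $\PP^{2n-1}$. The projectivizations of $\Ch_{(\11,\11)}(M)$ and of the subspace $\{x=0\}$ both have dimension $n-1$. By Kleiman's transversality theorem, a general twist makes them disjoint. For a good filtration $\Gamma$, the module $\gr M$ is then finite over $\CC[x]$. So $M$ is finite over $\CC[x]$, and its Hilbert function shows that the rank is $e$. The finite $S$-module $\bigoplus\Gamma_jt^j$ defines a lattice at the generic point of $H$. The Euler field $\sum x_i\partial_i$ maps this lattice into $z^2$ times itself, so the slope is at most $2$.
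\end{proof}

\section{Harmonic Metrics}

This section records the analytic theorems that we quote and derives two identities from them.

\subsection*{Existence and asymptotics}
Let $h$ be a Hermitian metric on the flat bundle $E$ over $\CC^n$. Define $\partial_h$ and $\delta_h$ by requiring that $\partial_h+\nabla^{0,1}$ and $\nabla^{1,0}+\delta_h$ be unitary connections. Denote their curvatures by $F_h$ and $F'_h$, and set $\Theta_h=\nabla^{1,0}-\partial_h$. Then $\Theta_h^\dagger=\nabla^{0,1}-\delta_h$, and the flatness of $\nabla$ gives $F_h+F'_h=-[\Theta_h,\Theta_h^\dagger]$.

\begin{theorem}[Kedlaya, Mochizuki]\label{quoted}
Let $E$ be a connection. There is a smooth projective variety $Y$, with a morphism to $\PP^n$ which is an isomorphism over $\CC^n$, such that $D=Y\setminus\CC^n$ has simple normal crossings and $E$ has good formal structure along $D$. Each subquotient of $E$ then has a Deligne--Malgrange filtration by locally free lattices on $Y$. These lattices are exact functors of the subquotient, and at a general point of $H$ they are given by $\ord$.

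For each $\lambda\in(0,1]$, a simple subquotient carries a metric $h_\lambda$ with the following properties.
\begin{enumerate}
\item We have $F_{h_\lambda}=\lambda^2F'_{h_\lambda}$, and $\frac{\lambda}{1+\lambda^2}\Theta_{h_\lambda}$ is the Higgs field of a harmonic bundle with metric $h_\lambda$.
\item Near a point of $D=\{z_1\cdots z_p=0\}$, the filtered bundle is a sum of filtered line bundles. Up to a power of $\sum\big|\log|z_i|\big|$, the metric $h_\lambda$ is comparable with the diagonal metric whose entries are the corresponding monomials in $|z_1|,\dots,|z_p|$.
\item The curvature $F_{h_1}$ is bounded with respect to a metric of Poincar\'e type on $Y\setminus D$.
\item The spectral cover of the Higgs field of $h_1$ is algebraic. Near a general point of $H$, its sheets differ from the forms $\frac12d\varphi_j$ by forms of logarithmic growth.
\end{enumerate}
\end{theorem}

The variety $Y$ is constructed in \cite{Ke} and \cite[Chapter~16]{M1}. The Deligne--Malgrange filtered bundle of a simple connection is stable, and its first two parabolic Chern characters vanish \cite[Chapters~14 and~16]{M1}. Replacing $\nabla$ by $\lambda\nabla$ changes neither fact, so \cite[Theorem~1.1]{M3} gives $h_\lambda$. Property (1) expresses its pluriharmonicity. For (2)--(4), see \cite[Chapters~7 and~21]{M1}. The constants in (2) depend on $\lambda$.

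Fix a projective embedding of $Y$, and let $\omega$ be the Fubini--Study form. On $\CC^n$, the embedding is given by polynomials $p_i$ with no common zero. Hence $\omega=dd^c\psi$ for $\psi=\log\sum|p_i|^2$, and the Nullstellensatz gives $|\psi|=O(\ell)$, where
\[
\ell(x)=\log(3+|x|).
\]
Let $\sigma_i$ define the components of $D$, with small smooth norms, and put $\chi=\sum\log(-\log\|\sigma_i\|^2)$. Then $0\le\chi=O(\log\ell)$. For a large constant $C_0$, the form $\omega_P=C_0\omega-dd^c\chi$ is a metric of Poincar\'e type.

For the rest of this section and in Section~4, the connection $E$ is simple, of rank $e$ and slope at most $m$, with $m\geq 1$. We write
\[
g=h_1,\qquad h=h_\lambda,\qquad \varepsilon=\lambda^2/(1+\lambda^2)\le\tfrac12 .
\]
The letter $C$ denotes constants which may depend on $E$ and on the choices above, but not on $\lambda$. Property (1) gives
\begin{equation}\label{curv}
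F_h=-\varepsilon[\Theta_h,\Theta_h^\dagger].
\end{equation}

\begin{lemma}\label{reference}
We have $|\Theta_g|_g\le C(1+|x|)^{m-1}$ on $\CC^n$. Moreover, $\int_\Lambda|F_g|\le C$ for every affine line $\Lambda$, with $C$ independent of $\Lambda$.
\end{lemma}

\begin{proof}
Let $\xi$ be a constant unit vector. By (4), the $j$-th coefficient of the characteristic polynomial of $\Theta_g(\xi)$ is a polynomial in $x$ of degree at most $j(m-1)$. So the eigenvalues are $O((1+|x|)^{m-1})$. Simpson's main estimate says that, for a harmonic bundle on the unit disc whose Higgs field has eigenvalues bounded by $b$, the Higgs field has norm at most $C(1+b)$ at the center \cite[Proposition~2.1]{M2}. This proves the first claim.

By (3), it remains to bound $\int_\Lambda\omega_P$. The potential $C_0\psi-\chi$ is subharmonic on $\Lambda$ and is at most $C\ell$. Hence its total mass is at most $C$.
\end{proof}

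\subsection*{Two identities}
Write $h=g(s\,\cdot,\cdot)$ and $L=\log s$. Restrict everything to an affine line with coordinate $\zeta$, identify forms with their coefficients, and put $\Delta=\partial_\zeta\partial_{\bar\zeta}$. Unmarked norms and adjoints refer to $g$. Set $X=\partial_gs$ and $X'=\delta_gs$, so that $X^*=\nabla_{\bar\zeta}s$ and $X'^*=\nabla_\zeta s$. We have
\begin{equation}\label{change}
\Theta_h=\Theta_g-s^{-1}X,\qquad \Theta_h^\dagger=\Theta_g^\dagger-s^{-1}X',
\end{equation}
where each $\dagger$ refers to its own metric. Likewise $F_h=F_g-\nabla_{\bar\zeta}(s^{-1}X)$ and $F'_h=F'_g+\nabla_\zeta(s^{-1}X')$. Since $(1-\varepsilon)F_h=\varepsilon F'_h$ and $F_g=F'_g$, we obtain
\begin{equation}\label{pde}
(1-\varepsilon)\nabla_{\bar\zeta}(s^{-1}X)+\varepsilon\nabla_\zeta(s^{-1}X')=K,\qquad K:=(1-2\varepsilon)F_g .
\end{equation}

\begin{lemma}\label{identities}
With $P=s/\tr s$, we have
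\begin{align}
\Delta\log\tr s&=\tr(PK)+(1-\varepsilon)\big|(\nabla_{\bar\zeta}P)P^{-1/2}\big|^2+\varepsilon\big|(\nabla_\zeta P)P^{-1/2}\big|^2,\label{first}\\
\varepsilon|\Theta_h|_h^2&\le4\varepsilon|\Theta_g|^2+\Delta|L|^2-2\tr(LK).\label{second}
\end{align}
The identity \eqref{first} also holds for every exterior power of $E$.
\end{lemma}

\begin{proof}
Multiply \eqref{pde} by $s$ and take traces. This gives
\[
\Delta\tr s=\tr(sK)+(1-\varepsilon)|s^{-1/2}X|^2+\varepsilon|s^{-1/2}X'|^2 .
\]
With $\tau=\tr s$, one has $|P^{-1/2}\partial_gP|^2=|s^{-1/2}X|^2/\tau-|\partial_\zeta\tau|^2/\tau^2$, and similarly for $\delta_g$. Taking adjoints yields \eqref{first}. The equation $F_h=\lambda^2F'_h$ passes to exterior powers, so the same proof applies to them.

Now multiply \eqref{pde} by $L$. At a given point, choose a $g$-orthonormal basis in which $s$ is diagonal with entries $s_i$. We find
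\[
\tfrac12\Delta|L|^2=\tr(LK)+(1-\varepsilon)Q(X)+\varepsilon Q(X'),
\]
where
\[
Q(X)=\sum_{i,j}\frac{\log s_i-\log s_j}{s_i(s_i-s_j)}|X_{ij}|^2\ \ge\sum_{s_i\le s_j}\frac{|X_{ij}|^2}{s_is_j}.
\]
By \eqref{change}, the $(i,j)$ entry of $\Theta_h$ in the associated $h$-orthonormal basis is
\[
\sqrt{s_i/s_j}\,(\Theta_g)_{ij}-X_{ij}/\sqrt{s_is_j}.
\]
So the entries with $s_i\le s_j$ contribute at most $2|\Theta_g|^2+2Q(X)$ to $|\Theta_h|^2_h$. The same computation for $\Theta_h^\dagger$ bounds the contribution of the other entries by $2|\Theta_g|^2+2Q(X')$. Since $\varepsilon\le1-\varepsilon$, we get \eqref{second}.
\end{proof}

\section{Distortion and Curvature}

We first bound the distance from $h$ to $g$. The exponent $e-1$ appears because consecutive eigenvalues of $s$ can separate by a factor of about $1/\varepsilon$ and no more. A larger gap would produce a submodule of $E$.

\begin{proposition}\label{distortion}
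After multiplying $h$ by a positive constant, we have
\[
\ell^{-C}g\ \le\ h\ \le\ \varepsilon^{-(e-1)}\ell^{\,C}g\qquad\text{on }\CC^n .
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{quoted}(2), we have $|L|=O(\log\ell)$ for each fixed $\lambda$. By \eqref{curv}, the traces of $F_h$ and $F_g$ vanish. So $\log\det s$ is pluriharmonic, and its growth forces it to be constant. For now we normalize $\det s=1$. We may assume that $e\ge2$.

\emph{Step 1: potentials.} For $0\le r\le e$, let $f_r=\log\tr\bigwedge^rs$. The identity \eqref{first}, applied on all lines, gives $dd^cf_r\ge-C\omega_P$. Hence $f_r-C\chi$ is $CC_0\,\omega$-plurisubharmonic on $Y\setminus D$. Its growth along $D$ is slower than logarithmic, so it extends across $D$ with the same property. For $0<r<e$, let $c_r$ be its supremum, and put $c_0=c_e=0$. Quasi-plurisubharmonic functions with supremum zero form a compact subset of $L^1(Y)$. Therefore
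\begin{equation}\label{potential}
f_r\le c_r+C\chi,\qquad\text{and $f_r-c_r$ is bounded in $L^1_{\rm loc}(\CC^n)$,}
\end{equation}
uniformly in $\lambda$. In particular, $s\le\exp(c_1)\ell^C$ and $s^{-1}\le\exp(c_{e-1})\ell^C$. The numbers $\gamma_r=2c_r-c_{r-1}-c_{r+1}$, for $0<r<e$, have sum $c_1+c_{e-1}$. So it suffices to prove that each $\varepsilon\exp(\gamma_r)$ is bounded.

\emph{Step 2: a flat limit.} Suppose that $\varepsilon\exp(\gamma_r)\to\infty$ along a sequence of values of $\lambda$. Work on $\bigwedge^rE$, with $P=\bigwedge^rs/\tr\bigwedge^rs$. Let $p_1\ge p_2$ be the two largest eigenvalues of $P$. The function $\log(p_1/p_2)$ differs from $2f_r-f_{r-1}-f_{r+1}$ by a bounded amount. By \eqref{potential}, it follows that $p_2/\varepsilon\to0$ locally in measure.

On each line $\Lambda$, the function $f_r$ is $o(\log|\zeta|)$. Jensen's formula, \eqref{first} and Lemma~\ref{reference} now give
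\begin{equation}\label{energy}
\int_\Lambda\big|(\nabla_{\bar\zeta}P)P^{-1/2}\big|^2+\varepsilon\big|(\nabla_\zeta P)P^{-1/2}\big|^2\le C,
\end{equation}
uniformly in $\Lambda$ and $\lambda$. Since $P$ is self-adjoint and $P\le1$, Fubini's theorem shows that $P$ is bounded in $W^{1,2}_{\rm loc}$. A subsequence converges, weakly in $W^{1,2}_{\rm loc}$ and almost everywhere, to an orthogonal projection $\Pi$ onto a line spanned by a decomposable vector.

We have $|P^{1/2}(1-P)|\le Cp_2^{1/2}$. By \eqref{energy}, the norm of $(\nabla P)(1-P)$ is at most $(p_2/\varepsilon)^{1/2}$ times a function which is bounded in $L^2_{\rm loc}$. So $(\nabla P)(1-P)$ tends to zero locally in measure. It is also bounded in $L^2_{\rm loc}$, and hence $(\nabla\Pi)(1-\Pi)=0$. In a flat frame, this says that the map $\ker\Pi$ to the Grassmannian has weak derivative zero. Thus $\ker\Pi=\ker w$ for a nonzero decomposable flat analytic section $w$ of $\bigwedge^rE^\vee$. In particular, $\Pi$ is smooth.

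\emph{Step 3: the limit is algebraic.} The curvature formula for the line bundle spanned by $w$ gives
\[
\Delta\log|w|^2\le C|F_g|+|\nabla_{\bar\zeta}\Pi|^2
\]
on every line. Average \eqref{energy} over the lines through the origin. By lower semicontinuity, the average of $\int_\Lambda|\nabla_{\bar\zeta}\Pi|^2$ is finite. By Jensen's formula, the mean of $\log|w|$ over the sphere of radius $\rho$ is then at most $C\log\rho$, for $\rho\ge2$.

Let $w_J$ be the coordinates of $w$ in an algebraic basis. Algebraic sections have polynomial growth for $g$, so the same bound holds for the mean of $\log\max|w_J|$. The entire functions $w_J$ have no common zero. Their ratios therefore have Nevanlinna characteristic $O(\log\rho)$, and so they are rational \cite{GK}. It follows that $w$ defines a $\nabla$-stable subspace of $E\otimes\CC(x)$ of dimension $e-r$. This contradicts the simplicity of $E$.
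\end{proof}

Next we tie $\lambda$ to the radius of a ball. Let $B_R\subset\CC^n$ be the ball of radius $R$ about the origin.

\begin{proposition}\label{flat}
If $R\ge3$ and $\lambda=R^{-m}$, then $|F_h|_h\le C(\log R)^2/R^2$ on $B_R$.
\end{proposition}

\begin{proof}
Fix $a\in B_R$ and a unit vector $\xi$, and restrict to the line $a+\zeta\xi$. Choose a cutoff function $\eta$, supported in $|\zeta|<2R$ and equal to $1$ on $|\zeta|\le R$, with $|\Delta\eta|\le CR^{-2}$. Proposition~\ref{distortion} gives $|L|\le C\log R$ on $B_{3R}$. Multiply \eqref{second} by $\eta$ and integrate. By Lemma~\ref{reference},
\[
\int_{|\zeta|\le R}\varepsilon|\Theta_h(\xi)|_h^2\le C\varepsilon R^{2m}+C(\log R)^2+C\log R\le C(\log R)^2 .
\]
The squared norm of the Higgs field of a harmonic bundle on a line is subharmonic, by the Bochner formula \cite{S2}. Thus $\varepsilon|\Theta_h(\xi)|_h^2\le C(\log R)^2/R^2$ at $a$. Now apply \eqref{curv}.
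\end{proof}

\section{Sections on Large Balls}

In this section, $E$ is any connection of rank $e$ and slope at most $m$, where $m\ge1$ is an integer. The radius $R$ runs through the large integers, and
\[
\rho=R/\log R .
\]

\subsection*{A reference metric}
Choose a composition series of $E$, with factors $E_1,\dots,E_q$ of ranks $e_1,\dots,e_q$, where $E_1$ is a submodule. Let $g_l$ be the metric $h_1$ of $E_l$.

The Deligne--Malgrange lattices are exact, so we can lift frames of the factors which are adapted to their filtrations. Locally on $Y$, this gives holomorphic isomorphisms $\sigma_\alpha\colon\bigoplus E_l\to E$ of filtered bundles which split the composition series. For a smooth partition of unity $\kappa_\alpha$ on $Y$, the sum $\sum\kappa_\alpha\sigma_\alpha$ is a smooth isomorphism over $\CC^n$. We use it to identify $E$ with $\bigoplus E_l$, and we set $g=\bigoplus g_l$. Then
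\[
\dbar_E=\dbar_0+\beta,
\]
where $\dbar_0$ is the direct sum operator and $\beta$ maps $E_j$ into $\bigoplus_{l<j}E_l$.

The maps $\sigma_\alpha^{-1}\sigma_{\alpha'}$ are unipotent and filtered. By Theorem~\ref{quoted}(2), they and their inverses have norm at most $\ell^C$. Measuring forms with $\omega$, we obtain
\begin{equation}\label{beta}
|\beta|_{g,\omega}\le\ell^C .
\end{equation}
Fix a small open ball $U$ about a general point of $H$, and let $\Omega$ be the cone of points of $\CC^n$ with direction in $U$. By the same norm estimate, each algebraic section $w$ of $E$ or $E^\vee$ satisfies
\begin{equation}\label{cone}
|w|_g\le C_w|x|^{\ord w}\ell^C\qquad\text{on }\Omega\cap\{|x|\ge1\}.
\end{equation}

\subsection*{Almost dual frames}
Put $c=m\sum_l(e_l-1)$, so that $c\le m(e-1)$.

\begin{proposition}\label{frames}
For each $R$, there are holomorphic sections $u_1,\dots,u_e$ of $E$ and $v_1,\dots,v_e$ of $E^\vee$ on $B_\rho$ with the following properties.
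\begin{enumerate}
\item The means of $|u_j|_g$ and $|v_i|_g$ over $B_\rho$ are at most $R^{o(1)}$ and $R^{c+o(1)}$, respectively.
\item For the matrix $G=(\langle v_i,u_j\rangle)$, the mean of $|G|$ over $B_\rho$ is at most $R^{o(1)}$, and $\det G(0)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $b_l=m\sum_{i\le l}(e_i-1)$. By Proposition~\ref{distortion} with $\lambda=R^{-m}$, a constant multiple $h^{(l)}$ of the metric $h_\lambda$ on $E_l$ satisfies
\[
R^{2b_{l-1}-o(1)}g_l\le h^{(l)}\le R^{2b_l+o(1)}g_l\qquad\text{on }B_\rho .
\]
Let $h=\bigoplus h^{(l)}$. Then $R^{-o(1)}g\le h\le R^{2c+o(1)}g$. Since $\beta$ lowers the index $l$, the bound \eqref{beta} gives $|\beta|_{h,\omega}\le R^{o(1)}$.

By Proposition~\ref{flat}, each $h^{(l)}$ has curvature at most $C\rho^{-2}$ on $B_\rho$. The weight
\[
\phi=C_1|x|^2/\rho^2+\psi/\log R
\]
is bounded on $B_\rho$, uniformly in $R$. For a large constant $C_1$, multiplication by $\exp(-\phi)$ makes the curvature of $h^{(l)}$, and of its dual, at least $(\omega/\log R)\otimes\id$ in the sense of Nakano. We use two consequences.
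\begin{itemize}
\item By the Ohsawa--Takegoshi theorem \cite{D2}, a unit vector in the fiber of $E_l$ at $0$ extends to a holomorphic section on $B_\rho$ whose mean square norm is at most $C$.
\item By H\"ormander's theorem \cite[VIII.6]{D1}, a $\dbar_0$-closed $(0,1)$-form $\alpha$ with values in $E_l$ can be written as $\dbar_0f$ with
\[
\int_{B_\rho}|f|_h^2\le C\log R\int_{B_\rho}|\alpha|_{h,\omega}^2 .
\]
\end{itemize}
All integrals are for Lebesgue measure, and both statements hold for the duals too.

Choose $h$-orthonormal bases of the fibers of the $E_l$ at $0$. Given a basis vector in $E_j$, extend it to a holomorphic section $f_j$ of $E_j$. Then solve
\[
\dbar_0f_l=-\sum_{l<i\le j}\beta_{li}f_i\qquad\text{for }l=j-1,\dots,1 .
\]
At each stage the right side is closed, because $\dbar_E^2=0$. The sum $\sum_{l\le j}f_l$ is a holomorphic section of $E$ whose mean square $h$-norm is at most $R^{o(1)}$. These sums are the sections $u_1,\dots,u_e$.

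The same construction on $E^\vee$, with the indices increasing, extends the dual basis to sections $v_1,\dots,v_e$ with the same bound for the dual of $h$. The matrix $G(0)$ is block triangular with identity blocks on the diagonal. The stated estimates follow from the Cauchy--Schwarz inequality and the comparison of $h$ with $g$.
\end{proof}

\subsection*{A flat ring of Taylor series}
Let $O$ be the ring of complex sequences $(a_R)$ with $|a_R|\le R^{o(1)}$, modulo the sequences which are eventually zero. It is a $\CC[t]$-algebra by $t\mapsto(1/R)$. Put
\[
\cO=O[[y_1,\dots,y_n]].
\]

\begin{lemma}\label{ring}
The ring $\cO$ is flat over $S$, and $(t,y_1,\dots,y_n)\cO\ne\cO$.
\end{lemma}

\begin{proof}
A nonzero polynomial in $1/R$ is eventually nonzero. So $O$ is torsion-free, hence flat, over $\CC[t]$, and $O[y]$ is flat over $S$. The adic completion of a flat module over a noetherian ring is flat \cite{Y}. Finally, $t$ is not a unit of $O$.
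\end{proof}

Given holomorphic functions $f_R$ on the balls $B_\rho$, we substitute $x=Ry$ in their Taylor series. This operation respects sums and products. On polynomials it agrees with the map $x_i\mapsto y_i/t$.

\begin{lemma}\label{taylor}
Let $a$ be an integer, and put $\Omega_\rho=\Omega\cap(B_\rho\setminus B_{\rho/2})$. If the mean of $|f_R|$ over $\Omega_\rho$ is at most $R^{a+o(1)}$, then the sequence $(f_R)$ defines an element of $t^{-a}\cO$.
\end{lemma}

\begin{proof}
The set $\Omega_\rho$ is invariant under scalars of modulus one. So each homogeneous part of $f_R$ satisfies the same bound on its mean. After rescaling $\Omega_\rho$ to a fixed set, the mean is a norm on the polynomials of a given degree. Hence, for each fixed $\alpha$, the coefficient of $x^\alpha$ is at most $R^{a+o(1)}\rho^{-|\alpha|}=R^{a-|\alpha|+o(1)}$ in modulus.
\end{proof}

\section{Bounds on the Equations}

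We can now pass from the balls to polynomial sections.

\begin{proof}[Proof of Theorem~\ref{identity}]
Take the sections of Proposition~\ref{frames}. The set $\Omega_\rho$ occupies a fixed proportion of $B_\rho$, so their bounds also hold for means over $\Omega_\rho$.

Choose finitely many homogeneous generators $wt^d$ of $\Hom_S(\tE,S)$. By \eqref{dualorder} and \eqref{cone}, the mean of $|\langle w,u_j\rangle|$ over $\Omega_\rho$ is at most $R^{d+1+o(1)}$. The sections $w$ generate $E^\vee$ over $\CC[x]$. So, by Lemma~\ref{taylor}, each $u_j$ defines an element of $E[t,t^{-1}]\otimes_S\cO$, and
\[
\langle wt^d,\,tu_j\rangle\in\cO .
\]
Because $\tE$ is reflexive, it is the kernel of the map from $E[t,t^{-1}]$ to $\bigoplus_wS[t^{-1}]/S$ given by these pairings. By flatness, $tu_j\in\tE\otimes_S\cO$. The same argument for the dual connection shows that $t^{c+1}v_i\in\widetilde{E^\vee}\otimes_S\cO$.

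The entries of $G$ lie in $\cO$, and $\det G$ has constant term $1$. Thus $G$ is invertible over $\cO$, and
\[
t^{c+2}\id_E=\sum_{i,j}(G^{-1})_{ji}\,(tu_j)\otimes(t^{c+1}v_i).
\]
Let $J$ be the image of $\tE\otimes_S\widetilde{E^\vee}$ in $\End_{\CC[x]}(E)[t,t^{-1}]$. Let $\mathfrak a$ be the homogeneous ideal of all $f\in S$ with $ft^{c+2}\id_E\in J$. The displayed formula and flatness give $\mathfrak a\cO=\cO$. A proper homogeneous ideal lies in $(t,y_1,\dots,y_n)$, so Lemma~\ref{ring} forces $\mathfrak a=S$. Therefore $t^{c+2}\id_E$ lies in the part of $J$ of degree $c+2$.

This is the required decomposition of $\id_E$, since $c\le m(e-1)$. The final assertion of the theorem follows by applying Lemma~\ref{wronskian} to the nonzero sections of $E^\vee$ which occur in it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The module $M$ is defined over a countable algebraically closed subfield $k_0$, which we embed in $\CC$. An isomorphism between two finitely presented modules is expressed by finitely many polynomial identities among the coefficients of finitely many operators. By the Nullstellensatz, a presentation of the required shape over $\CC$ yields one over $k_0$, and hence one over $k$. So we may take $k=\CC$. By Proposition~\ref{position}, we may assume that $M$ is a connection of rank $e$ and slope at most $2$.

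(2) Put $a=(5e-1)/2$, and let $V$ be the space of sections of order at most $a$. By Lemma~\ref{wronskian}, a nonzero element of $V$ vanishes at the origin to order less than $4e$. So $p=\dim V$ is at most $e\binom{n+4e}{n}$.

In Theorem~\ref{identity}, the sums of orders are at most $2e$. By Lemma~\ref{wronskian}, each factor then has order at most $a$. Hence $\id_M=\sum_{i=1}^pu_i\otimes v_i$, where $u_1,\dots,u_p$ is a basis of $V$ and $\ord v_i\le a$. Consider the relations
\begin{equation}\label{relations}
u_j=\sum_i\langle v_i,u_j\rangle u_i,\qquad \partial_lu_j=\sum_i\langle v_i,\partial_lu_j\rangle u_i .
\end{equation}
They have degree at most $2a+1=5e$. The first set presents $M$ over $\CC[x]$, as a direct summand of $\CC[x]^p$. The second set shows that the $A$-module defined by \eqref{relations} is generated over $\CC[x]$ by the $u_j$. So \eqref{relations} presents $M$ over $A$.

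(1) We begin with a form of the classical construction of cyclic vectors \cite{Ka}. The space $V$ maps onto the fiber of $M$ at $0$. We can therefore choose $w_0,\dots,w_{e-1}\in V$, one at a time, so that the derivatives $u,\partial_1u,\dots,\partial_1^{e-1}u$ of $u=\sum x_1^jw_j$ form a basis of that fiber. Set
\[
b=a+e-1,\qquad d=eb+\binom e2=4e^2-2e .
\]
Then $\ord u\le b$. The exterior product of these derivatives is a nonzero polynomial $W$, of degree at most $d$, times a generator of $\bigwedge^eM$. For any $w\in M$, Cramer's rule gives $Ww=\sum_jf_j\,\partial_1^ju$ with $\deg f_j\le\ord w+d-b-j$. Thus
\[
Ww\in A_{\le\ord w+d-b}\,u .
\]
Choose $\alpha$ with $|\alpha|\le d$ such that $\partial^\alpha(W)$ is a nonzero constant. The identity
\[
\partial^\alpha(W)\,w=\sum_{\gamma\le\alpha}(-1)^{|\gamma|}\binom{\alpha}{\gamma}\,\partial^{\alpha-\gamma}\big(W\,\partial^\gamma w\big)
\]
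and the bound $\ord\partial^\gamma w\le\ord w+|\gamma|$ show that
\[
w\in A_{\le\ord w+2d-b}\,u\qquad\text{for all }w\in M .
\]

In particular, $u$ generates $M$, and $u_i=P_iu$ with $\deg P_i\le2d-e+1$. We also have $u=\sum q_iu_i$, where $q_i=\langle v_i,u\rangle$ has degree at most $a+b$. Let $I$ be the annihilator of $u$. If $T\in I$, then $(Tq_i)_i$ is a relation among the $u_i$, and
\[
T=T\Big(1-\sum q_iP_i\Big)+\sum Tq_iP_i .
\]
So $I$ is generated by $1-\sum q_iP_i$ and by the operators obtained from \eqref{relations} on replacing each $u_i$ by $P_i$. Their degrees are at most $8e^2+e-1$ and $8e^2+1$, respectively. Both numbers are at most $9e^2$.
\end{proof}

The first corollary concerns the initial ideals studied in \cite{Sm}.

\begin{corollary}
Every holonomic $A_n(k)$-module of multiplicity $e$ is isomorphic to some $A/I$ such that, for each term order, $I$ has a Gr\"obner basis of degree at most
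\[
2\big(\tfrac{81}{2}e^4+9e^2\big)^{2^{2n-1}} .
\]
In particular, for fixed $n$ and $e$, only finitely many monomial initial ideals occur among these presentations.
\end{corollary}

\begin{proof}
By \cite{AL}, a left ideal of $A_n(k)$ generated in degree at most $d$ has, for each term order, a Gr\"obner basis of degree at most $2(d^2/2+d)^{2^{2n-1}}$. Take $d=9e^2$.
\end{proof}

For the second corollary, complete the cotangent bundle of $\PP^N$ to the projective bundle $Z=\operatorname{Proj}\operatorname{Sym}(T_{\PP^N}\oplus\cO_{\PP^N})$. Let $\mathcal L$ be the tensor product of $\cO_Z(1)$ with the pullback of $\cO_{\PP^N}(1)$; it is ample. We measure a characteristic cycle by the $\mathcal L$-degree of its closure in $Z$. By Kashiwara's equivalence, the statement also covers modules on any smooth subvariety of $\PP^N$.

\begin{corollary}
Let $\cM$ be a holonomic $\mathcal D$-module on $\PP^N_k$ whose characteristic cycle has degree $d$. For a general hyperplane $H$, the module $\cM$ is the minimal extension from $\PP^N\setminus H$ of a module $A_N/I$, where $I$ is generated in degree at most $9d^2$.
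\end{corollary}

\begin{proof}
Choose $H$ so that it contains the support of no composition factor of $\cM$. Then $\cM$ is the minimal extension of $M=\Gamma(\PP^N\setminus H,\cM)$.

Take a good filtration $F$ of $\cM$, and let $\Gamma_j$ be the image in $M$ of the global sections of $F_j\cM(jH)$. The fields $\partial_i$ are tangent to $H$, so $\Gamma$ is an exhaustive filtration compatible with the degree filtration of $A_N$. Homogenizing $\gr^F\cM$ gives a coherent sheaf $\mathcal G$ on $Z$ whose support cycle is the closure of the characteristic cycle. For large $j$,
\[
\dim\Gamma_j\le\sum_{i\le j}h^0\big(\gr_i^F\cM\,(j)\big)=h^0(\mathcal G\otimes\mathcal L^j)=d\,\frac{j^N}{N!}+O(j^{N-1}).
\]
By Bernstein's criterion \cite[Chapter~1]{Bj}, the multiplicity of $M$ is at most $d$. Apply Theorem~\ref{main}.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{identity} shows that multiplication by $t^{m(e-1)+2}$ on $\tE$ factors through a free $S$-module. One may ask whether the exponent can be lowered to zero by using a suitable good filtration in place of $\ord$. For a holonomic module $M$, this would mean that $\gr M$ can be chosen Cohen--Macaulay, which is a strong form of the equidimensionality theorem in \cite{Sm}. We do not prove this.
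\end{remark}

\end{document}
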